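# Manin's conjecture for compactifications of linear algebraic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant and equidistribution, for every smooth two-sided equivariant compactification of every connected linear algebraic group over a number field. We prove the same for one-sided compactifications of unipotent groups. In both cases we also obtain the Batyrev–Manin asymptotic for every big line bundle. The proof carries Maucourant's asymptotic limits of Haar measure over to the adeles.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$, and let $G$ be a connected linear algebraic $F$-group of dimension $n\ge1$. A *compactification* of $G$ is a smooth projective $F$-variety $X$ containing $G$ as a dense open subset. It is *one-sided* if the right translation action of $G$ extends to $X$, and *two-sided* if both translation actions extend.

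Let $L$ be a big line bundle with an adelic metric, continuous at every place and given by an integral model at almost all places. Let $H_L$ be its height. Let $a(L)$ be the least $a$ for which $aL+K_X$ is pseudo-effective. Let $b(L)$ be the codimension in $\operatorname{Pic}(X)_{\mathbb R}$ of the smallest face of the pseudo-effective cone containing $a(L)L+K_X$.

The conjectures of Manin and Batyrev–Manin [FMT, BM] predict that the number of points of height at most $B$, outside an exceptional set, is asymptotic to $cB^{a(L)}(\log B)^{b(L)-1}$. For $L=-K_X$, Peyre [P] predicts the constant and the limiting distribution (see also [BT2]).

### Previous results

For compactifications of groups, the conjecture has been proved one class at a time:

- for tori, by Batyrev–Tschinkel [BT1];
- for vector groups, by Chambert-Loir–Tschinkel [CLT];
- for two-sided compactifications of unipotent groups, by Shalika–Tschinkel [ST];
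- for wonderful compactifications of adjoint semisimple groups, by Shalika–Takloo-Bighash–Tschinkel [STT] and Gorodnik–Maucourant–Oh [GMO];
- for certain homogeneous spaces, which include two-sided compactifications of simple groups, by Gorodnik–Oh [GO] and Gorodnik–Takloo-Bighash–Tschinkel [GTT];
- for sufficiently split one-sided compactifications of the $ax+b$ group over $\mathbb Q$, by Tanimoto–Tschinkel [TT] and Wang [W].

The paper [TT] also computes the contribution of one-dimensional representations for a class of solvable groups. It records that the one-sided unipotent case is open, even for the Heisenberg group. To my knowledge there is also no general result for two-sided compactifications of $\mathrm{GL}_n$, of unitary groups, or of mixed groups such as parabolic subgroups. Bigness of $-K_X$ alone does not imply the conjectured asymptotic, even for rational threefolds [LT].

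### New results

**Theorem 1.** *Assume one of the following:*

*(i) $G$ is arbitrary and $X$ is two-sided;*

*(ii) $G$ is unipotent and $X$ is one-sided.*

*Then:*

*(A) For every adelically metrized big line bundle $L$ there is $c>0$ such that*
$$\#\{\gamma\in G(F):H_L(\gamma)\le B\}\sim c\,B^{a(L)}(\log B)^{b(L)-1}.$$

*(B) The class $-K_X$ is big. For every anticanonical height $H$ and every $f\in C(X(\mathbb A))$,*
$$\frac1{B(\log B)^{\operatorname{rk}\operatorname{Pic}X-1}}\sum_{\gamma\in G(F),\,H(\gamma)\le B}f(\gamma)\longrightarrow\alpha(X)\beta(X)\int_{X(\mathbb A)^{\rm Br}}f\,d\tau_X .$$

Peyre's invariants $\alpha,\beta,\tau_X$ are recalled in §9. There is no splitting or normal crossings hypothesis. By [BL, Theorem 1.2], removing a thin set does not change (B).

Applying (A) to an equivariant resolution of the closure of $G$ gives the following.

**Corollary 2.** *Let $G\subset\mathrm{PGL}_k$ be any connected closed subgroup of positive dimension, and let $H$ be a standard height on $\mathbb P^{k^2-1}$. Then $\#\{\gamma\in G(F):H(\gamma)\le B\}\sim cB^a(\log B)^{b-1}$ for some $c>0$, $a\in\mathbb Q_{>0}$ and $b\in\mathbb Z_{\ge1}$.*

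Unlike several of the works above, we obtain no error term. One-sided compactifications of non-unipotent groups are not treated.

### Method

Maucourant [M] rescales the Haar measure of a real semisimple group so that it converges to a measure on a larger space. The power of the logarithm is the dimension of a face of a polytope, found by separating bounded variables from variables of size $\log T$ [M, §2.3]. To count lattice points, matrix coefficients then need to decay only almost everywhere in the limit [M, Proposition 2.5].

We follow this plan adelically. Rescaled Haar measure converges to a product measure on $X(\mathbb A)$ (§5). A typical point for this measure is not an adele of $G$: every non-constant regular function is non-integral there at infinitely many places. The main new step is that matrix coefficients vanish at such points, for every $G$, apart from those coming from characters (§6). In case (ii) we use equidistribution on nilmanifolds instead (§7). The final unfolding is that of [DRS, EM], used adelically in [GMO].

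We write $O_v$ for the integers of $F_v$ and $q_v$ for the size of the residue field. We freely use the Zariski density of $G(F)$ in $G$.

## 2. Geometry

Since $G$ is affine, $X\setminus G$ is a divisor. Let $D_\alpha$ $(\alpha\in\mathcal A)$ be its components over $F$, and let $F_\alpha$ be the algebraic closure of $F$ in $F(D_\alpha)$. Put $M=\operatorname{Hom}_F(G,\mathbb G_m)$, and write $\operatorname{div}m=\sum m_\alpha D_\alpha$ for $m\in M$. Every unit on $G$ is a constant times a character, so there is an exact sequence
$$0\to M\to\mathbb Z^{\mathcal A}\to\operatorname{Pic}X\to\operatorname{Pic}G\to0.\tag{1}$$
The group $\operatorname{Pic}G$ is finite. The group $\operatorname{Pic}X$ is free, since $X$ is geometrically rational.

Let $\omega\neq0$ be a left-invariant $n$-form, and write $\operatorname{div}\omega=-\sum\kappa_\alpha D_\alpha$. Then $\kappa_\alpha\ge1$, because $\omega^{-1}$ is a wedge of vector fields that extend to $X$ and are tangent to $D_\alpha$.

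Suppose $V\subset F[G]$ is finite-dimensional and stable under both translations. Let $r_V$ be the representation on $V$ by right translation. Its matrix coefficients span $V$, since evaluations at points span $V^*$ and the corresponding coefficients are left translates of elements of $V$.

**Lemma 3.** *The $D_\alpha$ generate the effective cone. In particular this cone is closed and $-K_X$ is big.*

*Proof.* A multiple of any effective divisor is equivalent to a divisor $D'$ supported on the boundary. Then $V=H^0(X,\mathcal O(D'))\subset F[G]$ is non-zero. In case (i), the character $\det r_V$ is a section of $\mathcal O((\dim V)D')$, and its divisor lies in the boundary. In case (ii), $V$ contains a non-zero right-invariant function, that is, a constant, so $D'$ is effective. ∎

For an effective $\mathbb Q$-divisor $E=\sum e_\alpha D_\alpha$, put
$$I=\{\alpha:e_\alpha=0\},\qquad X^\circ=X\setminus\operatorname{Supp}E,$$
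$$b=\operatorname{rk}\operatorname{Pic}X^\circ=|I|-\operatorname{rk}(M\to\mathbb Z^I).$$
Consider the condition

$(*)$ $I\ne\emptyset$, and if $m\in M$ has $m_\alpha\ge0$ for all $\alpha\in I$, then $m_\alpha=0$ for all $\alpha\in I$.

By rationality, this condition passes to $m\in M_{\mathbb R}$.

**Theorem 4.** *Assume $(*)$, and let $H$ be the height of an adelic metric on $-K_X+E$. Then $\#\{\gamma\in G(F):H(\gamma)\le B\}\sim cB(\log B)^{b-1}$ with $c>0$.*

This implies Theorem 1(A). Indeed, by Lemma 3, $a(L)$ is a positive rational number and we can write $a(L)L+K_X\sim_{\mathbb Q}E$ with $E$ as above and of maximal support. As $E$ is not big, $I\neq\emptyset$. Adding a small multiple of $\operatorname{div}m$ to $E$ shows that maximality implies $(*)$. The components of $E$ generate the smallest face containing $E$, so $b=b(L)$. Take $H=H_L^{a(L)}$.

From now on we assume $(*)$. Call $(X,E)$ *rigid* if $F[X^\circ]=F$. Equivalently, every non-constant element of $F[G]$ has a pole along some $D_\alpha$ with $\alpha\in I$. Rigidity implies $(*)$, and $(X,0)$ is rigid. As in [BT2], the general case is fibred into rigid ones.

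**Lemma 5.** *There is a connected subgroup $N\neq1$ such that $N\backslash G$ is affine and $F[X^\circ]=F[N\backslash G]$. There is a rigid pair $(X_1,E_1)$ for $N$, of the same type (i) or (ii) and with the same $b$. For every $\gamma\in G(F)$, the function $x\mapsto H(x\gamma)$ on $N(F)$ is a height for $-K_{X_1}+E_1$.*

*Proof.* In case (i), $F[X^\circ]$ is a union of finite-dimensional spaces $V$ stable under both translations. It contains $\det r_V$, and by $(*)$ it contains $(\det r_V)^{-1}$. So it contains the coefficients of $r_V(g^{-1})$. It is therefore a Hopf subalgebra of $F[G]$, and equals $F[N\backslash G]$ with $N$ normal. It is integrally closed in $F[G]$ because $X^\circ$ is normal, so $N$ is connected.

In case (ii), let $V\subset F[X^\circ]$ be finite-dimensional and right-stable. The evaluation map $G\to V^*$ is an orbit map. Orbits of unipotent groups on affine varieties are closed, so $V$ generates $F[N_V\backslash G]$, where $N_V$ is the stabilizer. Take $N$ to be the smallest $N_V$.

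In either case we have an equivariant morphism $X^\circ\to N\backslash G$. Embed $N\backslash G$ equivariantly in a projective space, and resolve the closure of the graph equivariantly, without changing $X^\circ$. Replace $X$ by this resolution, and $E$ by its pullback plus the relative canonical divisor. This changes neither $X^\circ$ nor $H$.

Let $X_1$ be the fibre over the base point. By generic smoothness and homogeneity, it is a smooth compactification of $N$ of the required type, and $K_{X_1}=K_X|_{X_1}$. Put $E_1=E|_{X_1}$. The assertion about heights follows because translations preserve each $D_\alpha$.

We have $X^\circ\times_{N\backslash G}G\simeq X_1^\circ\times G$. Flat base change gives $F[X_1^\circ]\otimes F[G]=F[G]$, which is rigidity.

The map $X_1^\circ\times G\to X^\circ$ is a torsor under the connected group $N$. Hence the boundary components of $X_1^\circ$ and $X^\circ$ correspond bijectively, and $m$ and $m|_N$ have the same orders along them. In particular $N\ne1$. Finally, $M\to\operatorname{Hom}_F(N,\mathbb G_m)$ has finite cokernel. In case (i) this is because $N$ is normal, so the map between maximal torus quotients has finite kernel. In case (ii) both groups vanish. Thus $b$ is unchanged. ∎

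## 3. Heights and local measures

Choose local Weil functions $h_{\alpha,v}:G(F_v)\to\mathbb R$ for the $D_\alpha$. They are bounded below. Outside a finite set $S$ of places, $h_{\alpha,v}$ is $\log q_v$ times the intersection multiplicity with $D_\alpha$ on a smooth equivariant model. For $v\notin S$ put $K_v=G(O_v)$.

Put $h_v=(h_{\alpha,v})_\alpha$ and $h=\sum_vh_v:G(\mathbb A)\to\mathbb R^{\mathcal A}$. Let $\mathfrak a=\operatorname{Hom}(M,\mathbb R)$, with the Lebesgue measure giving $\operatorname{Hom}(M,\mathbb Z)$ covolume one. Define $\Lambda=(\operatorname{pr},\ell):\mathbb R^{\mathcal A}\to\mathfrak a\times\mathbb R$ by
$$\operatorname{pr}(u)(m)=\sum m_\alpha u_\alpha,\qquad \ell(u)=\sum(\kappa_\alpha+e_\alpha)u_\alpha.$$
The vector $\kappa+e$ does not lie in $M_{\mathbb Q}$. So we may prescribe the Weil functions on $M_{\mathbb Q}\oplus\mathbb Q(\kappa+e)$ and extend linearly. We use $-\log|m|_v$ for $\operatorname{div}m$, and the given metric for $\kappa+e$. Then $H=e^{\ell\circ h}$ extends the height to $G(\mathbb A)$, and $\operatorname{pr}\circ h$ is a homomorphism. Its kernel $G^1$ is unimodular and contains $\Gamma=G(F)$ as a lattice.

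Since $G$ preserves each $D_\alpha$, the function $h_v(gk)-h_v(g)$ extends continuously to $(g,k)\in X(F_v)\times G(F_v)$. It vanishes if $v\notin S$ and $k\in K_v$. Hence
$$h(gk)-h(g)\to0\quad\text{as }k\to1\text{ in }G(\mathbb A),\text{ uniformly in }g.\tag{2}$$
In case (i) the same holds for $h(kg)$.

Let $dg=\prod dg_v$ be the left Tamagawa measure, factored so that $dg_v(K_v)=1$ for $v\notin S$. The induced volume of $\Gamma\backslash G^1$ is the Tamagawa number $\tau(G)$. Put
$$\mu_v=e^{-\ell\circ h_v}dg_v,\qquad \mu=H^{-1}dg.$$
The measure $e^{-\sum\kappa_\alpha h_{\alpha,v}}|\omega|_v$ has continuous density on the compact space $X(F_v)$. As $E\ge0$, the measure $\mu_v$ is finite. Let $P_v$ be its normalization to a probability measure. The product $P=\prod P_v$ is a measure on $X(\mathbb A)$, concentrated on the unrestricted product $\prod G(F_v)$.

For $\alpha\in I$ and $v\notin S$, let $\Omega_{\alpha,v}\subset G(F_v)$ be the set of points that meet $D_\alpha$ with multiplicity one and meet no other boundary component. It is open and closed in $X(F_v)$, and $h_v$ is constant on it.

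Fix a closed set $Z\subset X\setminus G$, of codimension at least two in $X$, containing the singular locus of the boundary. A residue disc is *good* if it lies over a boundary point outside $Z$. We enlarge $Z$ and $S$ when needed.

A good disc over $D_\alpha$ determines a place $w\mid v$ of $F_\alpha$ of degree one. It has coordinates $z_1,\dots,z_n$ ranging over the maximal ideal of $O_v$, with $z_1$ an equation of $D_\alpha$. For $\alpha\in I$, the measure $\mu_v$ on this disc is a constant $1+O(q_v^{-1/2})$ times $dz_1\cdots dz_n$, and $\Omega_{\alpha,v}$ is given by $\operatorname{ord}z_1=1$.

The Lang–Weil estimates now give, for some $c_1>0$:

**(L)** For $\alpha\in I$ and each place $w\mid v$ of $F_\alpha$ of degree one, the good discs belonging to $w$ contribute $q_v^{-1}+O(q_v^{-3/2})$ to $\mu_v(\Omega_{\alpha,v})$. Apart from these contributions, $G(F_v)\setminus K_v$ has mass $O(q_v^{-1-c_1})$.

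For the last assertion, the discs over $Z$ and the points with $\operatorname{ord}z_1\ge2$ have mass $O(q_v^{-2})$. The discs over $D_\alpha$ with $\alpha\notin I$ have mass $O(q_v^{-1-e_\alpha})$.

## 4. Characters

In case (ii) put $\mathcal X=\mathcal X_0=\{1\}$. The following definitions concern case (i).

Choose a Levi decomposition $G=U\rtimes R$, and put $W=[G,U]$. Then $G/W=(U/W)\times R$, and $U/W$ is a vector group. Let $\iota:R^{sc}\to R$ be the simply connected cover of the derived group. The group
$$G^+=W(\mathbb A)\,\iota(R^{sc}(\mathbb A))$$
contains all commutators of $G(\mathbb A)$, because the commutator map of $R$ lifts to $R^{sc}$.

Embed $\mathbb R_{>0}$ diagonally at the infinite places. Let $A_\infty$ be the group generated by its images under the central $F$-cocharacters of $R$. Then $\operatorname{pr}\circ h$ identifies $A_\infty$ with $\mathfrak a$. Every $g\in G(\mathbb A)$ is uniquely $a_yg^1$ with $y\in\mathfrak a$ and $g^1\in G^1$, and $dg=dy\,dg^1$.

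Let $\pi$ be the right regular representation of $G^1$ on $\mathcal H=L^2(\Gamma\backslash G^1)$. Let $\mathcal H^{ab}$ be the space of $G^+$-fixed vectors. The abelian group $G^1/\overline{\Gamma G^+}$ has finite Haar measure, so it is compact. Therefore $\mathcal H^{ab}$ has as an orthogonal basis the countable group $\mathcal X$ of unitary characters of $G(\mathbb A)$ trivial on $\Gamma A_\infty G^+$. Define the subgroup
$$\mathcal X_0=\Big\{\chi\in\mathcal X:\sum_vP_v(\chi_v\ne1)<\infty\Big\}.$$
For $\chi\in\mathcal X_0$, the product $\chi(x)=\prod\chi_v(x_v)$ has only finitely many factors different from $1$, for $P$-almost every $x$.

Write $\delta_{\alpha,s}$ for the Dirac mass at $s$ times the $\alpha$-th basis vector of $\mathbb R^{\mathcal A}$. The next computation follows [BT1, CLT].

**Lemma 6.** *Let $\chi\in\mathcal X$. For each $\alpha\in I$ there is $\chi_\alpha$, either zero or a unitary Hecke character of $F_\alpha$ trivial on $\mathbb R_{>0}$, such that for almost all $v$,*
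$$(h_v)_*(\chi_v\mu_v)=\delta_0+\sum_{\alpha\in I}\ \sum_{w\mid v,\ \deg w=1}\frac{\chi_\alpha(w)}{q_v}\,\delta_{\alpha,\log q_v}+O_\chi(q_v^{-1-c_1})$$
*in total variation. We have $\chi\in\mathcal X_0$ if and only if $\chi_\alpha=1$ for all $\alpha\in I$. If $E=0$ and $\chi\in\mathcal X_0$, then $\chi_v=1$ for almost all $v$.*

*Proof.* We may take $c_1\le1/2$. In case (ii) the lemma is (L). In case (i), fix a non-trivial character $\psi$ of $\mathbb A/F$. Write $\chi=(\psi\circ\lambda)\chi'$, where $\lambda:G\to\mathbb G_a$ is an $F$-homomorphism and $\chi'$ factors through $R(\mathbb A)$.

*The factor $\chi'$.* Let $\mathcal T\to X$ be the universal torsor with trivial fibre over $1$. Over $\bar F$ it has only constant units and trivial Picard group [CTS, §2.1]. Its restriction $\tilde G$ to $G$ is a central extension of $G$ by a torus [CT, §5]. Hence $\operatorname{Pic}\tilde G_{\bar F}=0$, and the divisor map identifies the characters of $\tilde G_{\bar F}$ with the boundary divisors of $X_{\bar F}$. So the reductive quotient $\tilde R$ of $\tilde G$ sits in an exact sequence
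$$1\to R^{sc}\to\tilde R\xrightarrow{\ j\ }\prod_{\alpha\in\mathcal A}\operatorname{Res}_{F_\alpha/F}\mathbb G_m\to1.$$

The pullback of $\chi'$ descends to the open subgroup $j(\tilde R(\mathbb A))$ of $\prod\mathbb A_{F_\alpha}^\times$. By the Hasse principle for $R^{sc}$, it is trivial on the rational elements of this subgroup. It therefore extends to a product of unitary Hecke characters $\chi'_\alpha$. Each $\chi'_\alpha$ is trivial on $\mathbb R_{>0}$, since that group lifts to the split centre of $\tilde R$ and from there maps into $A_\infty$.

For almost all $v$, Lang's theorem and Hensel's lemma lift every $g\in G(F_v)$ to some $\tilde g\in\mathcal T(O_v)$. Suppose $g\in\Omega_{\alpha,v}$ lies in a good disc belonging to $w$. Then $j(\tilde g)$ is a uniformizer at $w$ and a unit in all other components. Thus $\chi'_v(g)=\chi'_\alpha(w)$.

*The factor $\psi\circ\lambda$.* If $\lambda$ has no pole along $D_\alpha$, then $\psi_v\circ\lambda=1$ on the good discs over $D_\alpha$. In this case put $\chi_\alpha=\chi'_\alpha$.

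If $\lambda$ has a pole of order $d\ge1$, put $\chi_\alpha=0$. On a good disc, $\lambda=u_0uz_1^{-d}$, where $u_0\in O_v^\times$ and $u\in O_v[[z]]$ has constant term one. For $v\nmid d$, replacing $z_1$ by $z_1u^{-1/d}$ preserves the measure and gives $\lambda=u_0z_1^{-d}$. The mean of $\psi_v\circ\lambda$ over $\operatorname{ord}z_1=1$ is $-1/(q_v-1)$ if $d=1$. It is zero if $d\ge2$, as one sees by multiplying $z_1$ by principal units. Together with (L), this proves the formula.

If all $\chi_\alpha=1$, these computations give $P_v(\chi_v\neq1)=O(q_v^{-1-c_1})$. If some $\chi_\alpha\neq1$, then $\sum q_w^{-1}$, taken over the places of degree one with $\chi_\alpha(w)\ne1$, diverges. For a Hecke character this is because $L(s,\chi_\alpha)$ has no pole at $1$. The computations then show that $\chi\notin\mathcal X_0$.

Finally let $E=0$ and $\chi\in\mathcal X_0$. Then $\lambda$ has no poles, so $\lambda=0$, and all $\chi'_\alpha$ are trivial. So $\chi$ is trivial on the image of $\tilde G(\mathbb A)$, which contains $G(F_v)$ for almost all $v$. ∎

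## 5. The limit of Haar measure

Let $\chi\in\mathcal X$, and let $f\in C(X(\mathbb A))$ depend only on the coordinates in a sufficiently large finite set $S'$. For $\alpha\in I$ put
$$\nu_\alpha=\sum_{\mathfrak n}\frac{\chi_\alpha(\mathfrak n)}{\mathrm N\mathfrak n}\,\delta_{\log \mathrm N\mathfrak n},$$
summed over the integral ideals of $F_\alpha$ prime to $S'$. If $\chi_\alpha=0$, this means $\nu_\alpha=\delta_0$. Let $\nu=\bigotimes\nu_\alpha$, a measure on $\mathbb R^I_{\geq 0}\subset\mathbb R^{\mathcal A}$.

By Hecke's theorem, $\sum_{\mathrm N\mathfrak n\le x}\chi_\alpha(\mathfrak n)=r_\alpha x+o(x)$. Here $r_\alpha=\operatorname{Res}_{s=1}\zeta^{S'}_{F_\alpha}(s)$ if $\chi_\alpha=1$, and $r_\alpha=0$ otherwise. Hence the translates $\nu_\alpha(\cdot+s)$ converge vaguely to $r_\alpha$ times Lebesgue measure as $s\to\infty$. Also $|\nu_\alpha|$ is uniformly bounded on unit intervals.

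For $v\notin S'$, convolve $(h_v)_*(\chi_v\mu_v)$ with the inverse Euler factors
$$\delta_0-\chi_\alpha(w)q_w^{-1}\delta_{\alpha,\log q_w}\qquad(\alpha\in I,\ w\mid v).$$
By Lemma 6 the result is $\delta_0+O(q_v^{-1-c_1})$. So the convolution of these measures over all $v\notin S'$ converges in total variation. Including the places in $S'$, we obtain
$$h_*(f\chi\mu)=\rho*\nu,\tag{3}$$
where $\rho$ is a *finite* complex measure supported in a translate of the positive orthant. The identity can be checked on bounded sets, where only finitely many places contribute.

By $(*)$, the restriction of $\ell$ to $\mathbb R^I$ is not a linear combination of the coordinates of $\operatorname{pr}$. So $\ker(\Lambda|_{\mathbb R^I})$ has dimension $b-1$. For $\varphi\in C_c(\mathfrak a\times\mathbb R)$ it follows that
$$\int|\varphi(\Lambda u+\Lambda x-(0,t))|\,d|\nu|(u)\ll\|\varphi\|_\infty(1+|t|)^{b-1},\tag{4}$$
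uniformly for $x\in\operatorname{supp}\rho$ and for $\varphi$ supported in a fixed compact set. Indeed, the relevant $u$ have size $O(1+|t|)$ and lie within bounded distance of a translate of that kernel. They are therefore covered by $O((1+|t|)^{b-1})$ unit cubes.

Put $h_E=\sum e_\alpha h_\alpha$, where the $h_\alpha$ are the coordinates of $h$.

**Lemma 7.** *There is a bounded function $\epsilon(r)$, tending to zero as $r\to+\infty$, such that for $B\ge1$,*
$$\#\{\gamma\in\Gamma:H(\gamma)\le B,\ h_E(\gamma)\ge r\}\le\epsilon(r)B(1+\log B)^{b-1}.$$

*Proof.* Take a small neighbourhood $C$ of $1$ in $G(\mathbb A)$ whose translates $\gamma C$ are disjoint. By (2), the count is at most a constant times $\int H\,d\mu$ over a region
$$\operatorname{pr}h=O(1),\qquad\log H\le\log B+O(1),\qquad h_E\ge r-O(1).$$
Apply (3) with $f=\chi=1$. The last condition involves only the variable of $\rho$, because $\nu$ lives on $\mathbb R^I$. Now sum (4) over unit intervals of $\log H$, which is bounded below. We may take $\epsilon(r)$ to be a constant times $|\rho|\{x:\sum e_\alpha x_\alpha\ge r-O(1)\}$. ∎

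**Until the last paragraph of §8, we assume that $(X,E)$ is rigid.**

Then $M\to\mathbb Z^I$ is injective, so $\Lambda|_{\mathbb R^I}$ is surjective. Give its fibres the quotient Lebesgue measure, and let
$$\Delta=\{u\in\mathbb R^I_{\ge0}:\Lambda u=(0,1)\}.$$
This is a compact polytope. By $(*)$ and Stiemke's theorem of the alternative, it contains a point with all coordinates positive. So $\operatorname{vol}\Delta>0$. Put
$$\sigma=\prod_{\alpha\in I}\operatorname{Res}_{s=1}\zeta_{F_\alpha}(s)\cdot\prod_v\Big(\mu_v(G(F_v))\prod_{\alpha\in I}\zeta_{F_\alpha,v}(1)^{-1}\Big),\qquad c_0=\sigma\operatorname{vol}\Delta,$$
where the Euler factors at infinite places are $1$. The product converges absolutely by (L).

For $\varphi\in C_c(\mathfrak a\times\mathbb R)$, define the rescaled Haar measure
$$d\mu_t^\varphi(g)=t^{1-b}\,\varphi(\Lambda h(g)-(0,t))\,d\mu(g).$$

**Proposition 8.** *For $f\in C(X(\mathbb A))$ and $\chi\in\mathcal X$,*
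$$\lim_{t\to\infty}\int f\chi\,d\mu_t^\varphi=\begin{cases}c_0\left(\int\varphi\right)\int f\chi\,dP&\text{if }\chi\in\mathcal X_0,\\0&\text{otherwise.}\end{cases}$$

*Proof.* By (3) and (4), the measures $\mu_t^\varphi$ have bounded total variation for $t\ge1$. So we may assume that $f$ depends on finitely many coordinates. We claim that, for each fixed $z\in\mathfrak a\times\mathbb R$,
$$t^{1-b}\int\varphi(\Lambda u+z-(0,t))\,d\nu(u)\longrightarrow\Big(\prod r_\alpha\Big)\operatorname{vol}\Delta\int\varphi.\tag{5}$$

By (4) and the uniform continuity of $\varphi$, it suffices to prove this after convolving each $\nu_\alpha$ with a continuous probability density of small support. Then $\nu_\alpha$ has a bounded density $d_\alpha$, which vanishes on $(-\infty,-1]$ and tends to $r_\alpha$ at $+\infty$.

Choose a linear section $s$ of $\Lambda|_{\mathbb R^I}$. As in [M], substitute $u=s(y)+tu'$ with $\Lambda u'=(0,1)$. The left side of (5) becomes
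$$\iint\varphi(y+z)\prod_{\alpha\in I} d_\alpha\big(s(y)_\alpha+tu'_\alpha\big)\,du'\,dy.$$
For $t\ge1$ the integrand is bounded and supported in a fixed compact set. For almost every $u'$ no coordinate vanishes, and the product tends to $1_\Delta(u')\prod r_\alpha$. Dominated convergence gives (5).

Now integrate (5) against $\rho$, using (4) for domination. If $\chi\notin\mathcal X_0$, some $r_\alpha$ is zero. If $\chi\in\mathcal X_0$, the construction of $\rho$ gives $\rho(\mathbb R^{\mathcal A})\prod r_\alpha=\sigma\int f\chi\,dP$. ∎

## 6. Case (i): decay at generic points

Call $x\in\prod_vG(F_v)$ *generic* if every non-constant $f\in F[G]$ satisfies $f(x_v)\notin O_v$ for infinitely many $v$.

Then $P$-almost every point is generic. Indeed, a non-constant $f$ has a pole along some $D_\alpha$ with $\alpha\in I$. By (L), $P_v(f\notin O_v)\gg q_v^{-1}$ for almost all $v$ that split completely in $F_\alpha$. The sum of these probabilities diverges. Apply the second Borel–Cantelli lemma and the countability of $F[G]$.

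The next theorem does not involve $X$. Its proof is a form of Mautner's argument in which the place tends to infinity. We use the adelic mixing theorem of [GMO, §1], reproved in [GO]:

**(AM)** If $J$ is a simply connected almost $F$-simple group, then matrix coefficients of mean-zero vectors in $L^2(J(F)\backslash J(\mathbb A))$ tend to zero at infinity in $J(\mathbb A)$.

**Theorem 9.** *Let $G$ be any connected linear algebraic $F$-group. Suppose $g_i\in G^1$ converges at every finite place to a generic point $x$. Then $\pi(g_i)\to0$ weakly on $(\mathcal H^{ab})^\perp$.*

*Proof.* By density, it suffices to consider $\Phi\perp\mathcal H^{ab}$ fixed by $K_v$ for almost all $v$. Let $\Psi$ be a weak limit point of $\pi(g_i)\Phi$. Then $\Psi\perp\mathcal H^{ab}$, so it suffices to prove that $G^+$ fixes $\Psi$.

For each such $v$, we have $g_{i,v}K_v=x_vK_v$ for large $i$. So $x_vK_vx_v^{-1}$ fixes $\Psi$.

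Consider the $F$-algebra of germs
$$\mathcal R=\prod_{v<\infty}F_v\Big/\bigoplus_{v<\infty}F_v.$$
The image $\mathcal O$ of $\prod O_v$ is an $F$-subalgebra, whose elements we call integral. Genericity says that $f(x)\notin\mathcal O$ for all non-constant $f\in F[G]$.

Let $\Sigma\subset G(\mathcal R)$ be the group generated by $G(\mathcal O)$ and $xG(\mathcal O)x^{-1}$. Then
$$\pi(y_v)\Psi\to\Psi\quad\text{as }q_v\to\infty,\text{ for every }y\in\Sigma.\tag{6}$$
Here $y_v$ is viewed as an adele supported at $v$. Property (6) is preserved by products. It holds on $xG(\mathcal O)x^{-1}$ by the invariance just proved. It holds on $G(\mathcal O)$ because any sequence $k_v\in K_v$ tends to $1$ in $G^1$.

*Step 1: $W(\mathbb A)$ fixes $\Psi$.* Let $N\subset U$ be a normal $F$-subgroup of $G$, of maximal dimension among those whose adelic points fix $\Psi$. Since $N$ is unipotent, $G\to G/N$ has a section as a map of varieties. So $\Psi$ descends to the corresponding space for $G/N$, and genericity and (6) are preserved. We may thus assume $N=1$, and must show that $G$ acts trivially on $\mathfrak u=\operatorname{Lie}U$.

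Suppose it does not. By genericity, $\operatorname{Ad}(x)\mathfrak u_{\mathcal O}\not\subset\mathfrak u_{\mathcal O}$. Let $\mathfrak m\subset\mathfrak u_{\mathcal R}$ be the Lie algebra generated by these two $\mathcal O$-modules. Then $\exp\mathfrak m\subset\Sigma$. Indeed, a nilpotent group generated by divisible subgroups is divisible, and divisible subgroups correspond to Lie $\mathbb Q$-subalgebras under the Mal'cev correspondence.

Start with a non-integral element of $\mathfrak m$, and take brackets with elements of $\mathfrak u$ for as long as a non-integral result is possible. By nilpotence we reach a non-integral $Y\in\mathfrak m$ with $[Y,\mathfrak u]\subset\mathfrak u_{\mathcal O}$. Let $\mathfrak z$ be the centre of $\mathfrak u$. The map $\operatorname{ad}:\mathfrak u/\mathfrak z\to\operatorname{End}\mathfrak u$ has an $F$-linear left inverse, so $Y\in\mathfrak z_{\mathcal R}+\mathfrak u_{\mathcal O}$. After subtracting an integral element,
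$$Y\in\mathfrak z_{\mathcal R}\setminus\mathfrak z_{\mathcal O},\qquad\exp(\mathcal OY)\subset\Sigma.$$

Choose finitely many $\gamma_k\in\Gamma$ such that the operators $\operatorname{Ad}\gamma_k$ form a basis of the span of $\operatorname{Ad}G$ in $\operatorname{End}\mathfrak z$. Put
$$\mathfrak l_v=\sum_kO_v\operatorname{Ad}(\gamma_k)Y_v.$$
The coordinates of $\operatorname{Ad}(g^{-1})$ in this basis are regular functions of $g$. So for almost all $v$,
$$Y_v\in\operatorname{Ad}(g_v)\mathfrak l_v\qquad\text{for all }g_v\in K_v.\tag{7}$$
Let $\Pi_v$ be the average of $\pi$ over the compact group $\exp\mathfrak l_v$. Every sequence of elements of these groups has its germ in $\Sigma$. Hence $\Pi_v\Psi\to\Psi$ by (6).

For $\xi\in\mathfrak z^*(F)$, consider the Fourier coefficient
$$\Psi_\xi(g)=\int_{\mathfrak z(\mathbb A)/\mathfrak z(F)}\Psi(\exp(z)g)\,\overline{\psi(\xi(z))}\,dz.$$
For each compact $C\subset G^1$, taking this coefficient is a bounded map $\mathcal H\to L^2(C)$. Right translation by $\exp z$ multiplies $\Psi_\xi(g)$ by $\psi(\xi(\operatorname{Ad}(g)z))$.

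Suppose $\xi(Y)\notin\mathcal O$. Then (7) shows that $(\Pi_v\Psi)_\xi$ vanishes on $C$ for infinitely many $v$. Hence $\Psi_\xi=0$.

Since $Y$ is not integral, the $\xi$ with $\Psi_\xi\ne0$ therefore do not span $\mathfrak z^*$. They form a $\Gamma$-stable set, because $\Psi_\xi(\gamma g)=\Psi_{\xi\circ\operatorname{Ad}\gamma}(g)$. Their common kernel thus defines a non-trivial normal $F$-subgroup of $G$ inside $U$, whose adelic points fix $\Psi$. This contradicts the choice of $N$.

*Step 2: $\iota(R^{sc}(\mathbb A))$ fixes $\Psi$.* By Step 1 we may assume $G=U\times R$. Let $J$ be an almost $F$-simple factor of $R^{sc}$. Conjugation lifts to an action $j\mapsto{}^gj$ of $G$ on $J$.

Choose a non-central $\gamma\in J(F)$ and put $y={}^x\gamma\in J(\mathcal R)$. By genericity, $y\notin J(\mathcal O)$. So $y_v\to\infty$ in $J(\mathbb A)$ along an infinite set of places. On the other hand, $\iota(y)=x\iota(\gamma)x^{-1}\in\Sigma$.

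Using the invariant probability measure on $J(F)\backslash J(\mathbb A)$, put
$$\mathsf E\Psi(g)=\int\Psi(\iota(j)g)\,dj.$$
The operator $\mathsf E$ is well defined on functions on $\Gamma\backslash G^1$. It commutes with right translations and fixes constants, so it preserves integrals. The function $\mathsf E\Psi$ is fixed by the normal subgroup $\iota(J(\mathbb A))$.

Put $\Psi'=\Psi-\mathsf E\Psi$ and $\Psi'_g(j)=\Psi'(\iota(j)g)$. For almost every $g$, the function $\Psi'_g$ is square-integrable with mean zero. Along our set of places, (6) gives
$$\|\Psi'\|^2=\lim\langle\pi(\iota y_v)\Psi',\Psi'\rangle=\lim\int_{\Gamma\backslash G^1}\big\langle({}^gy_v)\Psi'_g,\Psi'_g\big\rangle\,dg.$$
For fixed $g$ we have ${}^gy_v\to\infty$. The limit is zero by (AM) and dominated convergence. So $\iota(J(\mathbb A))$ fixes $\Psi$. ∎

**Corollary 10.** *If $\Phi\perp\mathcal H^{ab}$ and $\varphi\ge0$, then $\int|\langle\pi(g^1)\Phi,\Phi\rangle|\,d\mu_t^\varphi(g)\to0$.*

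*Proof.* Let $C_\varepsilon$ be the closure in $X(\mathbb A)$ of the set where the integrand is at least $\varepsilon$. The elements $g$ and $g^1$ have the same finite components. So by Theorem 9, $C_\varepsilon$ contains no generic point, and $P(C_\varepsilon)=0$. Since $C_\varepsilon$ is closed, Proposition 8 with $\chi=1$ gives $\mu_t^\varphi(C_\varepsilon)\to0$. Let $\varepsilon\to0$. ∎

## 7. Case (ii): equidistribution

Here $G$ is unipotent, $\mathfrak a=0$, and $\Gamma\backslash G(\mathbb A)$ is compact. We use the following consequence of the theorem of Green and Tao [GT, Theorem 2.9].

**(GT)** Let $\Gamma'$ be a lattice in a simply connected nilpotent Lie group $\mathcal N$. Let $\Phi\in C(\Gamma'\backslash\mathcal N)$ have mean zero, and fix $d$ and $\varepsilon>0$. There is a finite set of non-zero homomorphisms $\eta:\mathcal N\to\mathbb R$, with $\eta(\Gamma')\subset\mathbb Z$, having the following property. Let $Q(s)=\exp\sum_{i=1}^ds^iY_i$, and suppose that none of the functions $\eta\circ Q$ is integer-valued on $\mathbb Z$. Then for all $y\in\mathcal N$,
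$$\limsup_{k\to\infty}\Big|\frac1k\sum_{s=1}^k\Phi(Q(s)^{-1}y)\Big|\le\varepsilon.$$

To deduce this, approximate $\Phi$ by a Lipschitz function. All these sequences are polynomial for one fixed filtration. If the average of length $k$ is large, the cited theorem gives an $\eta$ in a fixed finite set such that the coefficients of $\eta\circ Q$ in the basis $\binom si$ lie within $O(k^{-i})$ of integers. Now let $k\to\infty$.

Let $\mathcal V$ consist of one place of $F$ above each rational prime that splits completely in all the $F_\alpha$. Then $\sum_{v\in\mathcal V}q_v^{-1}=\infty$.

**Lemma 11.** *Let $\Phi\in C(\Gamma\backslash G(\mathbb A))$ have mean zero and be fixed by a compact open subgroup $K'\subset G(\mathbb A_f)$. For distinct places $v_\alpha\in\mathcal V$ $(\alpha\in I)$, the $\mu$-average of $\Phi(y\prod x_\alpha)$ over $(x_\alpha)\in\prod\Omega_{\alpha,v_\alpha}$ tends to zero as $\min q_{v_\alpha}\to\infty$, uniformly in $y\in G(\mathbb A)$.*

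*Proof.* We may assume that $K'$ is a product of local groups. By strong approximation,
$$\Gamma\backslash G(\mathbb A)/K'=\Gamma'\backslash G(F_\infty),\qquad\Gamma'=\Gamma\cap K'.$$

*Polynomial arcs.* Write $p_\alpha=q_{v_\alpha}$, so $F_{v_\alpha}=\mathbb Q_{p_\alpha}$. By (L), we may restrict each $x_\alpha$ to a good disc. Fix $z_2,\dots,z_n$ in that disc. Then $x_\alpha$ becomes a point of $G(\mathbb Z_{p_\alpha}[[z_1]][z_1^{-1}])$ with bounded pole order. It factors as
$$x_\alpha=Q_\alpha(1/z_1)\,k_\alpha(z_1),\qquad k_\alpha\in G(\mathbb Z_{p_\alpha}[[z_1]]),$$
where $\log Q_\alpha$ is a polynomial with integral coefficients and no constant term. To see this, induct along a central series, splitting each central coordinate into its polar and regular parts. The degree of $\log Q_\alpha$ is at most some $d$ depending only on $G$ and $X$.

Apply (GT) with this $d$ and a given $\varepsilon$. Each of the finitely many $\eta$ equals $\operatorname{Tr}_{F/\mathbb Q}\circ\lambda$ for a non-zero $F$-homomorphism $\lambda:G\to\mathbb G_a$. By rigidity, $\lambda$ has a pole along some $D_\alpha$ with $\alpha\in I$. The polar part of $\lambda(x_\alpha)$ is $\lambda(Q_\alpha(1/z_1))$. After enlarging $Z$, its leading coefficient is a unit, and so
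$$\lambda(Q_\alpha(1/p_\alpha))\notin\mathbb Z_{p_\alpha}.\tag{8}$$

Put $z_1=p_\alpha/s_\alpha$. Then $s_\alpha$ is uniform in $\mathbb Z_{p_\alpha}^\times$. At a cost $O(1/p_\alpha)$ we let it range over $\mathbb Z_{p_\alpha}$. The factor $k_\alpha(z_1)$ lies in $K'$ and can be dropped.

We may take $y=y_\infty k$ with $k\in K'$. Conjugating $Q_\alpha$ by $k_{v_\alpha}$ removes $k$, and affects neither the degree nor (8). By the Chinese remainder theorem, it remains to bound the mean over $s\in\mathbb Z$ of
$$\Phi\Big(y_\infty\prod_\alpha Q_\alpha(s/p_\alpha)\Big).$$

*A global polynomial.* Since $F$ is dense in $\mathbb A_f$, we can choose $Y_i\in\operatorname{Lie}G$, defined over $F$, such that $Q(s)=\exp\sum_{i=1}^ds^iY_i$ satisfies
$$Q(s)_f\in\prod_\alpha Q_\alpha(s/p_\alpha)\,K'\qquad\text{for all }s\in\mathbb Z.$$
Here we approximate the finitely many coefficients; the compactness of $\widehat{\mathbb Z}$ gives uniformity in $s$. By left $\Gamma$-invariance, the function to be averaged is $\Phi(Q(s)_\infty^{-1}y_\infty)$.

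Let $\eta,\lambda,\alpha$ be as in (8). The element $\lambda(Q(1))\in F$ is non-integral at $v_\alpha$ and integral at the other places above $p_\alpha$. Since $p_\alpha$ splits completely, its trace $\eta(Q(1))$ is not an integer. So (GT) bounds the mean by $\varepsilon$. ∎

**Proposition 12.** *For $f\in C(X(\mathbb A))$ and $\Phi\in C(\Gamma\backslash G(\mathbb A))$ of mean zero, $\int f\Phi\,d\mu_t^\varphi\to0$.*

*Proof.* We condition on a few primes, in the spirit of Daboussi and Kátai. We may assume that $\Phi$ is as in Lemma 11 and that $f$ depends on finitely many coordinates.

Fix $\varepsilon>0$. Choose disjoint finite ordered sets $T_\alpha\subset\mathcal V$ $(\alpha\in I)$ avoiding those coordinates, and consisting of places so large that the averages in Lemma 11 are at most $\varepsilon$. Let $\mathcal B$ be the set of $x\in X(\mathbb A)$ such that, for some $\alpha$, no $v\in T_\alpha$ has $x_v\in\Omega_{\alpha,v}$. By (L), we can choose the $T_\alpha$ so that $P(\mathcal B)<\varepsilon$. The set $\mathcal B$ is open and closed, so by Proposition 8 it contributes $O(\varepsilon)$ in the limit.

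Partition the complement of $\mathcal B$ according to the first place $v_\alpha\in T_\alpha$ with $g_{v_\alpha}\in\Omega_{\alpha,v_\alpha}$, for each $\alpha$. On each part, fix all the other coordinates. The coordinates $g_{v_\alpha}$ then range freely over $\prod\Omega_{\alpha,v_\alpha}$, while $f$ and $h$ stay constant. By Lemma 11, the total contribution is $O(\varepsilon)$. ∎

## 8. Counting: proof of Theorem 4

For $f\in C(X(\mathbb A))$ and $\theta\in C_c(\mathbb R)$, put
$$\Theta_t(g)=f(g)H(g)^{-1}\theta(\log H(g)-t),\qquad N_t(f,\theta)=\sum_{\gamma\in\Gamma}\Theta_t(\gamma).$$
Let $\zeta\in C_c(G^1)$ and $\eta\in C_c(\mathfrak a)$ be probability densities supported near the identity. Put $\Phi(g)=\sum_\gamma\zeta(\gamma g)$.

In case (i), define the smoothed count
$$\begin{aligned}\tilde N_t&=\sum_\gamma\iiint\Theta_t(a_yk^{-1}\gamma k')\,\eta(y)\zeta(k)\zeta(k')\,dy\,dk\,dk'\\&=\iint\Theta_t(a_yg^1)\,\eta(y)\,\langle\pi(g^1)\Phi,\Phi\rangle\,dy\,dg^1.\end{aligned}$$
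In case (ii), define
$$\tilde N_t=\sum_\gamma\int\Theta_t(\gamma k)\zeta(k)\,dk=\int\Theta_t\Phi\,dg.$$
In both cases the second equality is unfolding.

In case (i), the projection of $\Phi$ to $\mathcal H^{ab}$ has matrix coefficient
$$\tau(G)^{-1}\sum_{\chi\in\mathcal X}|\hat\zeta(\chi)|^2\chi(g),\qquad\hat\zeta(\chi)=\int\zeta\bar\chi.$$
This series converges absolutely and uniformly. Apply Proposition 8 to it, with $\varphi=\eta\otimes\theta$, and apply Corollary 10 to the rest of $\Phi$. In case (ii), apply Propositions 8 and 12. In both cases,
$$t^{1-b}\tilde N_t\longrightarrow\frac{c_0}{\tau(G)}\Big(\int\theta\Big)\int f\,\Xi_\zeta\,dP,\qquad\Xi_\zeta=\sum_{\chi\in\mathcal X_0}|\hat\zeta(\chi)|^2\chi.\tag{9}$$

*Removing the smoothing.* Choose $\theta^+\in C_c(\mathbb R)$, non-negative and equal to one on the $1$-neighbourhood of $\operatorname{supp}\theta$. Fix $\varepsilon>0$. By (2) and the uniform continuity of $f$, if the supports of $\zeta$ and $\eta$ are small enough, then for all $t$,
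$$|N_t(f,\theta)-\tilde N_t|\le\varepsilon N_t(1,\theta^+).\tag{10}$$
Lemma 7 gives $N_t(1,\theta^+)=O(t^{b-1})$. Therefore
$$t^{1-b}N_t(f,\theta)\to\mathsf m(f)\int\theta,\qquad\text{where }\ \mathsf m(f)=\frac{c_0}{\tau(G)}\lim_{\zeta}\int f\,\Xi_\zeta\,dP.\tag{11}$$
The last limit is taken as the support of $\zeta$ shrinks to $1$. Both limits exist by (9) and (10).

*Positivity.* Let $C_0$ be the compact group dual to $\mathcal X_0$. The image of $\zeta\,dg^1$ in $C_0$ has an $L^2$ density, and $\Xi_\zeta$ is the convolution of this density with its reflection. As a function on $C_0$, it is thus continuous, non-negative, and positive at $1$.

The image of $P$ in $C_0$ gives positive mass to every neighbourhood of $1$. Indeed, take finitely many $\chi\in\mathcal X_0$. For a large finite set $S'$, with positive probability all $\chi_v(x_v)$ with $v\notin S'$ equal $1$. Independently, with positive probability the $x_v$ with $v\in S'$ are close to $1$.

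Hence $\int\Xi_\zeta\,dP>0$. Take $f=1$ and $\int\theta>0$, and fix $\zeta$ and $\eta$ of small support. Then (9) and (10) give $t^{b-1}\ll\tilde N_t\ll N_t(1,\theta^+)$. So $\mathsf m(1)>0$.

*The sharp cutoff.* Put $\theta_0(s)=e^s1_{s\le0}$. Then $\sum_{H(\gamma)\le B}f(\gamma)=B\,N_{\log B}(f,\theta_0)$. By Lemma 7, the range $s\le-r$ contributes $O(e^{-r}B(\log B)^{b-1})$. On the remaining range, approximate $\theta_0$ from above and below by continuous functions, first for $f\ge0$. We get
$$\sum_{H(\gamma)\le B}f(\gamma)=(\mathsf m(f)+o(1))\,B(\log B)^{b-1}.\tag{12}$$
This proves Theorem 4 for rigid pairs.

*The general case.* Let $N$ be as in Lemma 5. By the rigid case, each coset $N(F)\gamma$ contributes $(c_\gamma+o(1))B(\log B)^{b-1}$, with $c_\gamma>0$. Generators of $F[N\backslash G]=F[X^\circ]$ have polar divisors bounded by a multiple of $E$. So the points with $h_E(\gamma)\le r$ have images of bounded height in $N\backslash G$, and by Northcott's theorem they lie in finitely many cosets. By Lemma 7, all the other cosets together contribute at most $\epsilon(r)B(1+\log B)^{b-1}$. Let $B\to\infty$ and then $r\to\infty$. The sum $c=\sum c_\gamma$ over the cosets converges, and Theorem 4 holds with this constant. ∎

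## 9. Peyre's constant: proof of Theorem 1(B)

Let $E=0$, so $I=\mathcal A$ and $b=\operatorname{rk}\operatorname{Pic}X$. Peyre's invariants are
$$\alpha(X)=\frac1{(b-1)!}\int_{\operatorname{Eff}(X)^\vee}e^{-\langle-K_X,u\rangle}du,\qquad\beta(X)=\#H^1(F,\operatorname{Pic}X_{\bar F}),$$
$$\tau_X=|d_F|^{-n/2}L^*(1,\operatorname{Pic}X_{\bar F})\prod_vL_v(1,\operatorname{Pic}X_{\bar F})^{-1}\,\|\omega^{-1}\|_v|\omega|_v.$$
Here $du$ gives $(\operatorname{Pic}X)^\vee$ covolume one, $d_F$ is the discriminant, and $L^*$ is the leading coefficient at $s=1$.

Let $\operatorname{Sha}(G)$ be the Tate–Shafarevich set of $G$. We use three results of Sansuc [S, §§3, 8–10]; see also [CT, Théorème 9.4] and [R, §1]. They are unconditional by work of Kottwitz and Chernousov, and the unipotent radical does not affect them.

1. The closure of $G(F)$ in $\prod G(F_v)$ is an open normal subgroup with finite abelian quotient $A(G)$. The closure of $G(F)$ in $X(\mathbb A)$ is $X(\mathbb A)^{\rm Br}$.
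2. $\#A(G)\cdot\#\operatorname{Sha}(G)=\beta(X)$.
3. $\tau(G)=\#\operatorname{Pic}G/\#\operatorname{Sha}(G)$.

*The characters.* By Lemma 6, each $\chi\in\mathcal X_0$ extends continuously to $\prod G(F_v)$, and so is a character of $A(G)$. Conversely, a character of $A(G)$ is trivial on $G(F_v)$ for almost all $v$. It is trivial on the connected group $A_\infty$. It is trivial on $G^+$ by weak approximation for $W$ and $R^{sc}$. So $\mathcal X_0$ is the dual of $A(G)$; in case (ii) both groups are trivial. Since $\hat\zeta(\chi)\to1$, formula (11) and orthogonality give
$$\mathsf m(f)=\frac{\#A(G)\operatorname{vol}\Delta}{\tau(G)}\int_{X(\mathbb A)^{\rm Br}}f\,\sigma\,dP.$$

*The measure.* Let $\bar M$ be the character module of $G_{\bar F}$. By definition,
$$dg=|d_F|^{-n/2}L^*(1,\bar M)^{-1}\prod_vL_v(1,\bar M)|\omega|_v.$$
The sequence (1) over $\bar F$ gives $\prod_\alpha\zeta_{F_\alpha}(s)=L(s,\bar M)\,L(s,\operatorname{Pic}X_{\bar F})$, factor by factor. Also $e^{-\ell\circ h_v}=\|\omega^{-1}\|_v$. Substituting in the definition of $\sigma$ gives $\sigma P=\tau_X$.

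*The polytope.* By (1) and Lemma 3, $\Delta$ is the slice $\langle-K_X,u\rangle=1$ of $\operatorname{Eff}(X)^\vee$. Since $\mathbb Z^{\mathcal A}/M$ is free, our measure on $\ker\operatorname{pr}$ gives $(\mathbb Z^{\mathcal A}/M)^\vee$ covolume one. This lattice contains $(\operatorname{Pic}X)^\vee$ with index $\#\operatorname{Pic}G$. Hence $\operatorname{vol}\Delta=\#\operatorname{Pic}G\cdot\alpha(X)$.

Therefore
$$\frac{\#A(G)\operatorname{vol}\Delta}{\tau(G)}=\alpha(X)\,\#A(G)\,\#\operatorname{Sha}(G)=\alpha(X)\beta(X),$$
and (12) is Theorem 1(B). ∎
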